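\documentclass[12pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\uSA}{\textnormal{uSA}}
\newcommand{\REF}{\textnormal{REF}}
\newcommand{\PAR}{\textnormal{PAR}}
\newcommand{\In}{\mathrm{In}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\first}{\mathrm{first}}
\newcommand{\link}{\mathrm{link}}
\newcommand{\back}{\mathrm{back}}
\newcommand{\rst}{\!\restriction\!}
\newcommand{\at}[2]{\langle #1,#2\rangle}

\title{Proof Systems That Prove Their Own Lower Bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

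\begin{document}
\maketitle

\begin{abstract}
Resolution has no short proof that an unsatisfiable formula is hard for Resolution \cite{AM,Garlik}. Pudl\'ak \cite{Pudlak20} asked whether a proof system can prove any lower bound on itself. We show that natural systems can. (1) Sherali--Adams with unary coefficients proves its own exponential lower bound for a family of Tseitin formulas. For every $s\le 2^{\delta n}$ it refutes, in size polynomial in $n$ and $s$, the statement that the formula with $n$ variables has a refutation of length $s$. (2) For every $d$, the same system with $d$ levels of extension variables proves its own exponential lower bound for the parity principle. This proof has quasi-polynomial size and uses only $d$ levels. On formulas of logarithmic width, every bounded-depth Frege system is simulated by one of the systems in~(2).
\end{abstract}

\section{Introduction}

A lower bound on the length of propositional proofs is itself a propositional fact. For a proof system $P$, a CNF $F$ and a number $s$, the \emph{refutation statement} is a CNF whose satisfying assignments describe $P$-refutations of $F$ of length $s$ \cite{Pudlak03}. To refute it is to prove the lower bound $s$. We say that $P$ \emph{proves its own lower bound} if there are unsatisfiable formulas $F$, and bounds $s$ superpolynomial in their size, for which the refutation statements for $P$ have $P$-refutations of size polynomial in $s$.

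Resolution does not prove its own lower bounds. Atserias and M\"uller \cite{AM} showed this for a relativized refutation statement, on the way to proving that Resolution is NP-hard to automate. Garl\'{\i}k \cite{Garlik} showed that the plain statement requires resolution refutations of exponential length, for every unsatisfiable $F$ and every bound above a fixed polynomial in its size. Pudl\'ak \cite{Pudlak20} pointed out that, apart from Resolution, it was wide open whether a proof system can prove any of its own lower bounds, and he judged this question more important than automatability. It is raised again in \cite{PAP}.

Much of the work around this question points to a negative answer. Pich and Santhanam \cite{PS} gave evidence that lower bound statements are hard for strong systems. Santhanam and Tzameret \cite{ST} proposed iterated lower bound statements as a general source of hard formulas. Known formalizations of lower bound arguments take place in something stronger than the system under study. Extended Frege proves lower bounds for Resolution \cite{CP,PAP} and for bounded-depth Frege \cite{BPU}. The strength needed for resolution lower bounds, and its relation to the weak pigeonhole principle and to bounded-depth Frege, is studied in \cite{LLR,PAP2,WPHP}. Constructive versions of several lower bound methods are given in \cite{KPS}.

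One can manufacture a positive example by adding lower bounds as axioms, or by requiring proofs to carry data tailored to a lower bound argument. The question is of interest for systems that are studied for their own sake, and for statements that describe a refutation and nothing else. We give positive answers of this kind.

\subsection{Results in This Paper}

Our first system is Sherali--Adams with coefficients written in unary, denoted by $\uSA$. We use its presentation as circular Resolution \cite{AL,BB}, in which a proof may contain cycles but each derived clause is used at most once. There is no restriction on the width of clauses. The refutation statement $\REF^F_s$ for $\uSA$ is written in the same unary style as the statement of \cite{Garlik}.

\begin{theorem}\label{thm:one}
There are $\delta>0$ and an explicit infinite family of unsatisfiable Tseitin formulas on graphs of bounded degree with the following property. If $F$ in the family has $n$ variables and $s\le 2^{\delta n}$, then $\REF^F_s$ has a $\uSA$ refutation of length $(ns)^{O(1)}$, which can be constructed in time $(ns)^{O(1)}$.
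\end{theorem}

To our knowledge this is the first example of a standard proof system, with its usual measure of size, that proves its own lower bound.

From a resolution proof of a large enough resolution lower bound for $F$ one can decide in polynomial time whether $F$ is satisfiable \cite{PAP}. The corresponding problem for $\uSA$ is NP-hard.

\begin{corollary}\label{cor:pap}
For every integer $c\ge1$ there is a polynomial time algorithm that maps a CNF $\varphi$ to a CNF $F$, satisfiable if and only if $\varphi$ is, together with a $\uSA$ refutation of $\REF^F_s$ for $s=|F|^c$.
\end{corollary}

In low degree, $\uSA$ does not simulate Resolution \cite{GHJ}, so one might attribute Theorem~\ref{thm:one} to the weakness of the system. Our second theorem shows that the phenomenon recurs above every bounded-depth Frege system. Let $\uSA_d$ be $\uSA$ with $d$ levels of extension variables, each abbreviating a DNF in variables of lower levels. As for Res(log), terms and clauses are required to have width logarithmic in the size. We say that a refutation of size $2^k$ has \emph{complexity} $k$. On CNFs of logarithmic width, $\uSA_{e+1}$ polynomially simulates Frege proofs of depth $e$ (Proposition~\ref{prop:sim}).

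Let $\REF^F_{d,k}$ say that $F$ has a $\uSA_d$ refutation of complexity $k$. For odd $N$, let $\PAR_N$ be the polynomial size CNF saying that $N$ points have a perfect matching.

\begin{theorem}\label{thm:two}
For every $d\ge1$ there are $\epsilon>0$ and $c$ such that, for all sufficiently large odd $N$ and all integers $k$ with $3\log N\le k\le N^{\epsilon}$, the formula $\REF^{\PAR_N}_{d,k}$ has a $\uSA_d$ refutation of complexity at most $k^c$.
\end{theorem}

Thus $\uSA_d$ proves its own lower bound $s$, for $s$ up to $2^{N^\epsilon}$, in size $2^{(\log s)^c}$. The point is that the same $d$ occurs on both sides. Unlike the bound in Theorem~\ref{thm:one}, this bound is quasi-polynomial, and we do not know whether it can be made polynomial. Neither theorem decides the question for bounded-depth Frege itself, or for Sherali--Adams with binary coefficients.

The lower bound arguments that we formalize are built from known ideas. Theorem~\ref{thm:one} uses Grigoriev's local distributions for Tseitin formulas \cite{Grigoriev} as a weight function on all clauses, in the manner of the pseudo-measures of \cite{dRPR}. Theorem~\ref{thm:two} uses the evaluation of formulas by matching decision trees \cite{KPW,PBI}, which Beame and Pitassi \cite{BP} applied to separate the parity principle from the pigeonhole principle. It also uses Razborov's proof of the switching lemma by encoding \cite{Razborov}; see \cite{Beame} for versions with matchings. Our contribution is to arrange each argument as a sum of inequalities that are no deeper than the proof they speak about.

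\subsection{Outline of the Paper}

Section~\ref{sec:prelim} defines $\uSA$ and gives two tools for building refutations. Section~\ref{sec:ref} lists the clauses of $\REF^F_s$. Theorem~\ref{thm:one} and Corollary~\ref{cor:pap} are proved in Section~\ref{sec:one}. Section~\ref{sec:ext} introduces $\uSA_d$ and its refutation statement, and Section~\ref{sec:two} proves Theorem~\ref{thm:two}.

\section{Preliminaries}\label{sec:prelim}

Logarithms are binary, $[s]=\{1,\dots,s\}$, and $|F|$ is the size of $F$. We put $x^1=x$ and $x^0=\neg x$. Clauses and terms are sets of literals with no complementary pair, and their \emph{width} is their cardinality. The empty term is written $1$. For a clause $C$, let $\overline C$ be the term consisting of the negations of its literals. A term \emph{violates} a CNF $H$ if it contains $\overline C$ for some $C\in H$. The restriction of $F$ by a partial assignment $\alpha$ is $F\rst\alpha$. A decision tree never queries a variable whose value it already knows, and we identify its paths with terms.

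\begin{definition}
A $\uSA$ \emph{refutation} of a CNF $H$ is a list of inferences of three kinds:
\begin{itemize}
\item an \emph{axiom} has no premise, and its conclusion contains a clause of $H$;
\item a \emph{cut} has premises $C\lor x$, $C\lor\neg x$ and conclusion $C$;
\item a \emph{split} has premise $C$ and conclusions $C\lor x$, $C\lor\neg x$.
\end{itemize}
Here $x$, the \emph{pivot}, does not occur in $C$. Every clause must occur at least as often as a conclusion as it does as a premise, and the empty clause strictly more often. The \emph{length} is the number of inferences.
\end{definition}

The order of the inferences plays no role. To see that the system is sound, fix an assignment satisfying $H$ and count false conclusions minus false premises. Each inference contributes $0$, while the total is at least $1$. If each clause $C$ is read as the monomial $\overline C$ in variables and their negations, a refutation becomes a Sherali--Adams identity with unary coefficients; see \cite{AL,BB}.

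We build refutations by adding inequalities. Fix $H$, and let $f,g$ be formal integer combinations of terms. A \emph{splitting relation} is a combination $\pm(t-(t\land x)-(t\land\neg x))$. We write
\[ f\preceq g \quad\text{at cost } c \]
if all coefficients of $g-f$ can be made nonnegative by adding at most $c$ summands, each a splitting relation or a term violating $H$. Such inequalities can be added and chained, and their costs add. We write $f\equiv g$ if $f\preceq g$ and $g\preceq f$. The permitted summands are exactly the expressions ``conclusions minus premises'' of the three kinds of inference. Hence $1\preceq0$ at cost $c$ means that $H$ has a refutation of length at most $c$.

\begin{lemma}\label{lem:refine}
Let $t$ be a term, and extend it along the paths of a decision tree with $m$ leaves that does not query the variables of $t$. Let $f$ be the sum of some of the resulting terms. Then $f\preceq t$. If all the omitted terms violate $H$, then also $t\preceq f$. Both inequalities have cost at most $2m$.
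\end{lemma}
\begin{proof}
The difference between $t$ and the sum of all its extensions is a sum of $m-1$ splitting relations, one for each inner node. In the first inequality the omitted terms are left with positive coefficients. In the second they are cancelled by adding them.
\end{proof}

\begin{lemma}\label{lem:identity}
Let $f$ be a combination of terms of width at most $w$, and let $B$ be the sum of the absolute values of its coefficients. If $f$ evaluates to $0$ on every assignment, then $f$ is a sum of at most $2^wB$ splitting relations of width at most $w$.
\end{lemma}
\begin{proof}
Repeatedly replace a term $t\land\neg x$ by $t-(t\land x)$. Each replacement subtracts a splitting relation, and a term with $j$ negative literals needs $2^j-1$ replacements. What remains is a multilinear polynomial that vanishes on the Boolean cube, so it is zero.
\end{proof}

\section{Refutations with $s$ Cuts and $s$ Splits}\label{sec:ref}

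It is convenient to fix the number of inferences of each kind.

\begin{proposition}\label{prop:pad}
Suppose that some clause $C\in F$ omits some variable $x$ of $F$. If $F$ has a $\uSA$ refutation of length at most $s$, then it has one with exactly $s$ cuts, $s$ splits and $4s$ axioms.
\end{proposition}
\begin{proof}
Add splits of $C$ on $x$, each with one new axiom for its premise. Add cuts deriving $C$ on $x$, each with two new axioms. There are now at most $4s$ axioms, and further ones can be added freely.
\end{proof}

Call the positions at which such a refutation holds a clause its \emph{ports}. An axiom $a$ has one port, also called $a$. A cut or split $u$ has ports $u,u^0,u^1$, holding $C$, $C\lor x^0$ and $C\lor x^1$. One more port $\bot$ holds the empty clause. Let $\Out$ be the set of ports of conclusions, and let $\In$ consist of $\bot$ and the ports of premises. The counting condition in the definition of a refutation says that there is an injection from $\In$ to $\Out$ that preserves clauses.

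The formula $\REF^F_s$ has four kinds of variables. The variable $D(p,\ell)$ says that the literal $\ell$ is in the clause at port $p$. The variable $I(a,E)$ says that axiom $a$ contains the clause $E\in F$. The variable $V(u,x)$ says that $u$ has pivot $x$. Finally, $L(p,q)$ says that the injection sends $p\in\In$ to $q\in\Out$. The clauses are as follows. No port holds complementary literals, and $\bot$ is empty:
\begin{equation}\label{c:empty}
\neg D(p,x)\lor\neg D(p,\neg x),\qquad \neg D(\bot,\ell).
\end{equation}
Each axiom contains a clause of $F$:
\begin{equation}\label{c:ax}
\textstyle\bigvee_{E\in F}I(a,E),\qquad \neg I(a,E)\lor D(a,\ell)\quad(\ell\in E).
\end{equation}
Each cut or split has a pivot, which occurs in the prescribed way for $b\in\{0,1\}$:
\begin{gather}
\textstyle\bigvee_x V(u,x),\label{c:piv}\\
\neg V(u,x)\lor\neg D(u,x^b),\quad \neg V(u,x)\lor D(u^b,x^b),\quad \neg V(u,x)\lor\neg D(u^b,x^{1-b}).\label{c:pivlit}
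\end{gather}
Its three ports agree on all other literals:
\begin{equation}\label{c:agree}
\neg V(u,x)\lor\neg D(p,\ell)\lor D(p',\ell)\qquad(p\ne p'\text{ in }\{u,u^0,u^1\},\ \ell\notin\{x,\neg x\}).
\end{equation}
The $L$-variables define an injection that preserves clauses, where $p'\ne p$ and $q'\ne q$:
\begin{gather}
\textstyle\bigvee_{q}L(p,q),\qquad \neg L(p,q)\lor\neg L(p,q'),\qquad \neg L(p,q)\lor\neg L(p',q),\label{c:inj}\\
\neg L(p,q)\lor\neg D(p,\ell)\lor D(q,\ell),\qquad \neg L(p,q)\lor D(p,\ell)\lor\neg D(q,\ell).\label{c:same}
\end{gather}
The formula has size polynomial in $s$ and $|F|$. It is satisfiable exactly when $F$ has a refutation with $s$ cuts, $s$ splits and $4s$ axioms.

\section{An Upper Bound on Lengths of uSA Refutations of uSA Refutation Statements}\label{sec:one}

This section proves Theorem~\ref{thm:one}. We first show that $\uSA$ can carry out any lower bound argument based on weights for the clauses in a small set of variables. We then construct such weights.

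\begin{definition}
Let $0\le\Delta\le\Lambda$ be integers. A $(\Lambda,\Delta)$-\emph{weighting} of a CNF $G$ assigns to each clause $C$ in the variables of $G$ an integer $W(C)\in[0,\Lambda]$ such that $W(\emptyset)=\Lambda$, $W(C)=0$ whenever $C$ contains a clause of $G$, and
\[ 0\le W(C)-W(C\lor x)-W(C\lor\neg x)\le\Delta \]
whenever $x$ does not occur in $C$.
\end{definition}

\begin{lemma}\label{lem:formal}
Let $\alpha$ assign all but $m$ variables of $F$. Suppose that $F\rst\alpha$, as a CNF in these $m$ variables, has a $(\Lambda,\Delta)$-weighting $W$, and that $s\Delta<\Lambda$. Then $\REF^F_s$ has a $\uSA$ refutation of length $\Lambda\,4^m(s|F|)^{O(1)}$. Given $W$, it can be constructed in time polynomial in this bound.
\end{lemma}

\begin{proof}
Extend $W$ to all clauses in the variables of $F$: put $W(C)=0$ if $\alpha$ satisfies $C$, and $W(C)=W(C\rst\alpha)$ otherwise. This is a $(\Lambda,\Delta)$-weighting of $F$. Indeed, if $\alpha$ assigns $x$, then one of $C\lor x$, $C\lor\neg x$ has weight $0$ and the other has weight $W(C)$.

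Call a literal \emph{relevant} if $\alpha$ does not falsify it. For a port $p$ and a clause $C$, let $\at pC$ be the term that contains $D(p,\ell)$ for each relevant $\ell\in C$ and $\neg D(p,\ell)$ for each relevant $\ell\notin C$. Let $\mathcal C$ be the set of the $3^m$ clauses in the unassigned variables, and put
\[ w_p=\sum_{C\in\mathcal C}W(C)\,\at pC. \]
We derive inequalities between these sums by Lemma~\ref{lem:refine}. The decision trees are made of two operations. To \emph{scan} a list of variables is to query them in order until one is true. To \emph{verify} a term is to query its literals in order until one is false. Each operation has linearly many outcomes.

\emph{The empty clause.} Verify $\at\bot\emptyset$. Every failure violates \eqref{c:empty}, so $1\preceq\at\bot\emptyset$ and
\begin{equation}\label{e:goal} \Lambda\preceq w_\bot. \end{equation}

\emph{Axioms.} Let $C\in\mathcal C$ have $W(C)>0$. Every $E\in F$ has a relevant literal outside $C$, since otherwise $C$ would contain the clause $E\rst\alpha$ of $F\rst\alpha$. So if we extend $\at aC$ by scanning $I(a,\cdot)$, every outcome violates \eqref{c:ax}. Hence
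\begin{equation}\label{e:ax} w_a\preceq0. \end{equation}

\emph{Cuts and splits.} Fix $u$. Let $\mathrm{piv}_x$ be the term saying that the scan of $V(u,\cdot)$ stops at $V(u,x)$. For $C\in\mathcal C$ and a variable $x$ of $F$ not occurring in $C$, put
\[ e_{x,C}=\mathrm{piv}_x\land\at uC\land\at{u^0}{C\lor x^0}\land\at{u^1}{C\lor x^1}. \]
We claim that
\begin{equation}\label{e:triple}
w_u\equiv\sum_{x,C}W(C)\,e_{x,C},\qquad w_{u^b}\equiv\sum_{x,C}W(C\lor x^b)\,e_{x,C},\qquad \sum_{x,C}e_{x,C}\preceq1.
\end{equation}
For the first relation, extend $\at uC$ by scanning $V(u,\cdot)$. If there is no pivot, or the pivot $x$ occurs in $C$, then \eqref{c:piv} or \eqref{c:pivlit} is violated. Otherwise verify $e_{x,C}$. Every failure violates \eqref{c:pivlit} or \eqref{c:agree}.

For the second, take $C'\in\mathcal C$ and extend $\at{u^b}{C'}$ by the same scan. Unless \eqref{c:piv} or \eqref{c:pivlit} is violated, the scan finds a pivot $x$ such that either $x^b\in C'$ or $\alpha$ falsifies $x^b$. Put $C=C'\setminus\{x^b\}$. In both cases $\at{u^b}{C'}=\at{u^b}{C\lor x^b}$ and $W(C')=W(C\lor x^b)$. Now verify $e_{x,C}$ as before. Each pair $(x,C)$ arises exactly once, except when $\alpha$ satisfies $x^b$, and then $W(C\lor x^b)=0$.

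For the third, scan $V(u,\cdot)$, verify that port $u$ holds no literal satisfied by $\alpha$, and query the remaining $2m$ relevant variables of that port. If they describe a clause $C$ not mentioning the pivot $x$, verify $e_{x,C}$. The terms $e_{x,C}$ are distinct paths of this tree.

From \eqref{e:triple} and the definition of a weighting we obtain
\begin{equation}\label{e:rule}
w_u\preceq w_{u^0}+w_{u^1}+\Delta,\qquad w_{u^0}+w_{u^1}\preceq w_u.
\end{equation}

\emph{The injection.} Let $\mathrm{lk}_{p,q}$ be the term saying that $L(p,q)$ is true and that all other variables $L(p,\cdot)$ and $L(\cdot,q)$ are false. Put
\[ z_{p,q}=\sum_{C\in\mathcal C}W(C)\,\bigl(\mathrm{lk}_{p,q}\land\at pC\land\at qC\bigr). \]
For $p\in\In$, extend $\at pC$ by scanning $L(p,\cdot)$ to find $q$, and then verifying $\mathrm{lk}_{p,q}\land\at qC$. Every failure violates \eqref{c:inj} or \eqref{c:same}, so $w_p\preceq\sum_q z_{p,q}$. For $q\in\Out$, extend $\at qC$ by scanning $L(\cdot,q)$ to find $p$, and then verifying $\mathrm{lk}_{p,q}\land\at pC$. The first part of Lemma~\ref{lem:refine} gives $\sum_p z_{p,q}\preceq w_q$. Therefore
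\begin{equation}\label{e:link} \sum_{p\in\In}w_p\preceq\sum_{q\in\Out}w_q. \end{equation}

Now add \eqref{e:goal}, \eqref{e:link}, the inequality \eqref{e:ax} for each axiom, the first inequality of \eqref{e:rule} for each cut, and the second for each split. All the sums $w_p$ cancel, leaving $\Lambda\preceq s\Delta$. As $s\Delta<\Lambda$, this gives $1\preceq0$. The trees used have $4^m(s|F|)^{O(1)}$ leaves in total, and each is used with multiplicity at most $\Lambda$.
\end{proof}

A \emph{Tseitin formula} on a loopless multigraph has a variable for each edge and a charge in $\{0,1\}$ for each vertex. Its clauses exclude, for each vertex, the assignments to the incident edges whose parity differs from the charge. It is unsatisfiable if the total charge is odd. We write $\partial S$ for the set of edges leaving a vertex set $S$. The distributions in the next proof go back to \cite{Grigoriev}.

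\begin{lemma}\label{lem:weights}
Let $G$ be a Tseitin formula on a multigraph with $v$ vertices, where $4$ divides $v$. Suppose that $|\partial S|\ge2|S|$ whenever $|S|\le v/2$. Then $G$ has a $(2^{v/2},2^{v/4})$-weighting, whose values are computable by linear algebra in time $2^{O(v)}|G|^{O(1)}$.
\end{lemma}
\begin{proof}
For a set $Y$ of at most $v/2$ edges, let $\mathcal S_Y$ be the family of vertex sets $S$ with $|S|\le v/2$ and $\partial S\subseteq Y$. Each of them has $|S|\le|Y|/2\le v/4$. So $\mathcal S_Y$ is closed under union and symmetric difference. In particular it has a largest member, and it is an $\mathbb F_2$-vector space of dimension at most $|Y|/2$.

To $S\in\mathcal S_Y$ associate the equation saying that the parity of $\partial S$ equals the total charge of $S$. This association is linear, and $\partial S=\emptyset$ only for $S=\emptyset$. Hence the equations form a consistent system closed under sums. Let $\nu_Y$ be the uniform distribution on its solutions in $\{0,1\}^Y$. Each solution has probability $2^{-j}$ for an integer $j$ with $|Y|/2\le j\le|Y|$. If $Y\subseteq Y'$, then the equations for $Y'$ that mention only $Y$ are precisely the equations for $Y$. Thus $\nu_Y$ is the marginal of $\nu_{Y'}$.

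For a clause $C$ with variable set $Y$, put $W(C)=2^{v/2}\Pr_{\nu_Y}[C\text{ is false}]$ if $|Y|\le v/2$, and $W(C)=0$ otherwise. These are integers, and $W(\emptyset)=2^{v/2}$. If $|Y|\le v/2$ and $C$ contains a clause belonging to a vertex $z$, then $\{z\}\in\mathcal S_Y$, so $W(C)=0$. The difference $W(C)-W(C\lor x)-W(C\lor\neg x)$ vanishes unless $|C|=v/2$. In that case it equals $W(C)\le2^{v/4}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:one}]
There are explicit multigraphs of bounded degree on $4^j$ vertices, $j\ge1$, whose edge expansion is bounded below by a positive constant \cite{GG}. Delete loops and repeat each edge a constant number of times, to get multigraphs $\Gamma_j$ satisfying the hypothesis of Lemma~\ref{lem:weights}. Take disjoint copies of $\Gamma_1,\dots,\Gamma_J$ and join each to the next by one edge. Let $F$ be a Tseitin formula of odd total charge on this graph. It has $n=\Theta(4^J)$ variables. Choose the constant $\delta$ so that $\delta n<4^{J-1}$.

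Given $s\le2^{\delta n}$, take the least $j$ such that $v=4^j$ satisfies $s<2^{v/4}$. Then $j\le J$ and $v\le\max\{4,16\log s\}$. There is an assignment $\alpha$ to the edges outside $\Gamma_j$ that satisfies all vertices outside $\Gamma_j$. To find it, contract $\Gamma_j$ to the root of a spanning tree, set the edges outside the tree to $0$, and assign the tree edges starting from the leaves. The formula $F\rst\alpha$ is a Tseitin formula on $\Gamma_j$ with $m=O(v)$ variables. Apply Lemmas \ref{lem:weights} and~\ref{lem:formal}, noting that $2^{v/2}4^m=(2s)^{O(1)}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:pap}]
Let $T$ be a formula from Theorem~\ref{thm:one} with $n=\Theta(|\varphi|)$ variables, disjoint from those of $\varphi$, and let $z$ be a new variable. Put
\[ F=\{z\lor C: C\in\varphi\}\cup\{\neg z\lor C: C\in T\}. \]
Then $F$ is satisfiable if and only if $\varphi$ is. We may take $n$ large enough that $|F|^c\le2^{\delta n}$. Setting $z=1$ and assigning the variables of $\varphi$ arbitrarily restricts $F$ to $T$. Add these values to $\alpha$ in the preceding proof.
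\end{proof}

\section{Extension Variables of Bounded Depth}\label{sec:ext}

\begin{definition}
The variables of a CNF $F$ have \emph{level} $0$. A \emph{gate of level} $i\ge1$ is a nonempty list $g=(t_1,\dots,t_m)$ of terms in variables of levels below $i$. It introduces variables $y_1,\dots,y_m$ of level $i$, where $y_j$ stands for $t_1\lor\dots\lor t_j$. Its clauses are
\begin{equation}\label{c:gate}
\neg y_{j-1}\lor y_j,\qquad \neg t_j\lor y_j,\qquad \neg y_j\lor y_{j-1}\lor\ell\quad(\ell\in t_j)
\end{equation}
for $j\in[m]$, with $y_0$ read as $0$.

A $\uSA_d$ \emph{refutation} of $F$ consists of gates of levels at most $d$ and a $\uSA$ refutation of $F$ together with their clauses. It has \emph{complexity} at most $k$ if its length and its number of new variables are at most $2^k$, and all terms of its gates and all clauses of its inferences have width at most $k$.
\end{definition}

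Our decision trees will run on arbitrary assignments, which need not satisfy \eqref{c:gate}. We say that a tree \emph{finds an error} if its path violates the CNF being refuted, including the clauses of the gates. The next lemma says that a gate can be searched for its first true term, and that a wrong answer can be exposed.

\begin{lemma}\label{lem:search}
For each gate $(t_1,\dots,t_m)$ there is a decision tree of depth $O(\log 2m)$ that returns $h\in[m]\cup\{\infty\}$ and has the following properties on every assignment.
\begin{enumerate}[label=\textnormal{(S\arabic*)}]
\item\label{S1} If $h\ne\infty$ and $t_h$ is false, then querying the variables of $t_h$ finds an error.
\item\label{S2} If $j<h$ and $t_j$ is true, then querying the variables of $t_j$ and $O(\log 2m)$ others finds an error.
\end{enumerate}
\end{lemma}
\begin{proof}
If $y_m=0$, return $\infty$. Otherwise use binary search to find $h$ with $y_{h-1}=0$ and $y_h=1$. Then \ref{S1} follows from the third kind of clause in \eqref{c:gate}. In \ref{S2} we already know some $j'\ge j$ with $y_{j'}=0$. If $y_j=0$, the clause $\neg t_j\lor y_j$ is false. Otherwise binary search between $j$ and $j'$ finds a false clause of the first kind.
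\end{proof}

Fix a Frege system over $\{\lor,\neg\}$, whose refutations end in $\neg(x\lor\neg x)$. The depth of a formula is the largest number of blocks of consecutive disjunctions on a path. The following is a form of the usual conversion to tree-like proofs \cite{Krajicek}. It places our systems among the familiar ones and is not needed for Theorem~\ref{thm:two}.

\begin{proposition}\label{prop:sim}
If a CNF of width $O(\log S)$ has a Frege refutation of size $S$ and depth $e$, then it has a $\uSA_{e+1}$ refutation of complexity $O(\log S)$.
\end{proposition}
\begin{proof}
Give each subformula $A$ a literal $[A]$. A variable is its own literal, and $[\neg A]=\neg[A]$. For a disjunction, use the last variable of a gate listing the literals of its maximal subformulas that are not disjunctions. If an equation $[A\lor B]=[A]\lor[B]$ fails, then $O(\log S)$ queries find an error: search the true side for a true disjunct, using \ref{S1}, and apply \ref{S2} to the other side.

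Add a gate of level $e+1$ that lists $\neg[A]$ for the lines $A$ in order, and search it. Unless \ref{S1} or \ref{S2} finds an error, either the last line is true, or we have a false line whose premises are true. If the false line is an initial clause, query its literals and, should one be true, apply \ref{S2}. In the other cases one of a constant number of the equations above fails, because the rules are sound and finite in number. So a tree of depth $O(\log S)$ always finds an error, and Lemma~\ref{lem:refine} gives $1\preceq0$.
\end{proof}

We now define $\REF^F_{d,k}$, for $|F|\le2^{O(k)}$. Put $s=2^k$. The described refutation has the ports of Section~\ref{sec:ref}, and on each of the $d$ levels it has $s$ gates with $s$ terms each. We denote the variables of gate $g$ by $y_{g,j}$. The description consists of these items:
\begin{itemize}
\item each term $t_{g,j}$, of width at most $k$, in variables of levels below that of $g$;
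\item the clause $C_p$ at each port $p$, of width at most $k$;
\item for each axiom, the name of a clause of $F$ or of a gate;
\item for each cut or split, its pivot;
\item $\link(p)\in\Out$ for each $p\in\In$, and $\back(q)\in\In$ for each $q\in\Out$.
\end{itemize}
Since $\uSA_d$ works with narrow clauses, each item is written in binary. It takes $O(k^2)$ bits, and every string of bits is read as some legal value. The description must meet these conditions:
\begin{itemize}
\item $C_\bot$ is empty;
\item for each axiom $a$, the clause $C_a$ contains the named clause;
\item for each $u$, the pivot $y$ does not occur in $C_u$, and $C_{u^b}=C_u\lor y^b$ for $b\in\{0,1\}$;
\item for each $p\in\In$, we have $\back(\link(p))=p$ and $C_{\link(p)}=C_p$.
\end{itemize}
Each single condition is decided by a decision tree that reads a constant number of items. The clauses of $\REF^F_{d,k}$ are the negations of the rejecting paths of these trees. If $F$ is as in Proposition~\ref{prop:pad} and has width less than $k$, then any $\uSA_d$ refutation of $F$ of complexity at most $k$ can be padded to a satisfying assignment.

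Finally we define $\PAR_N$. Each vertex $u\in[N]$ has a string $z_u$ of $\lceil\log N\rceil$ variables, and a fixed surjection $\eta_u$ from strings to $[N]\setminus\{u\}$ tells which partner the string names. For every $u$ and all strings $a,b$ such that $v=\eta_u(a)$ has $\eta_v(b)\ne u$, there is a clause saying that $z_u\ne a$ or $z_v\ne b$. The formula has $O(N^3)$ clauses of width $2\lceil\log N\rceil$, and it is unsatisfiable for odd $N$.

\section{The Upper Bound at Every Depth}\label{sec:two}

This section proves Theorem~\ref{thm:two}. Fix $d$, let $\epsilon=1/(3\cdot6^d)$, and let $N$ and $k$ be as in the theorem. All implicit constants depend only on $d$. Put
\[ s=2^k,\qquad K=3k,\qquad r=2Kk,\qquad N_d=2r+1,\qquad N_{i-1}=N_i^6\quad(i\in[d]). \]
All $N_i$ are odd, and $N_0\le k^{3\cdot6^d}\le N$ once $N$ is large.

Two families of gates will appear. The \emph{described} gates belong to the refutation that $\REF^{\PAR_N}_{d,k}$ speaks about. Their variables and those of $\PAR_N$ are the described variables. The \emph{auxiliary} gates belong to the refutation that we construct. Let $H$ be $\REF^{\PAR_N}_{d,k}$ together with the clauses of the auxiliary gates, which are defined below. Throughout, $\beta$ is an arbitrary assignment to the variables of $H$.

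A function of $\beta$ is \emph{shallow} if it is computed by a decision tree of depth $k^{O(1)}$. If it is numerical, we also require its values to be integers of absolute value $2^{k^{O(1)}}$. A sum of $2^{k^{O(1)}}$ shallow functions is \emph{light}. For light $f,g$ we write $f\lesssim g$ if, as functions of $\beta$,
\[ g-f=P+Q, \]
where $P$ is a sum of $2^{k^{O(1)}}$ nonnegative shallow functions, and $Q$ is a signed sum of $2^{k^{O(1)}}$ terms of width $k^{O(1)}$ that violate $H$. We may add or chain $2^{k^{O(1)}}$ such inequalities.

\begin{lemma}\label{lem:rules}
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item\label{Ra} If $1\lesssim0$, then $H$ has a $\uSA$ refutation of length $2^{k^{O(1)}}$ and width $k^{O(1)}$.
\item\label{Rb} Let $f,g$ be light. Suppose that some tree of depth $k^{O(1)}$ finds an error whenever $f(\beta)\ne g(\beta)$. Then $f\lesssim g$.
\item\label{Rc} Let $f,g_1,\dots,g_m$ be nonnegative and shallow, with $m\le2^{k^{O(1)}}$. Suppose that some tree of depth $k^{O(1)}$, whenever $f(\beta)>0$, either finds an error or outputs $j$ with $f(\beta)\le g_j(\beta)$. Then $f\lesssim\sum_j g_j$.
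\end{enumerate}
\end{lemma}
\begin{proof}
For \ref{Ra}, write $P$ as a nonnegative combination of paths. The formal sum $1+P+Q$ vanishes everywhere, so by Lemma~\ref{lem:identity} it is a sum of $2^{k^{O(1)}}$ splitting relations. Adding them to $-1$ gives $P+Q$, and the negative coefficients of $Q$ are cancelled by adding violating terms. So $1\preceq0$.

For \ref{Rb} and \ref{Rc}, let $\chi$ be the sum of the paths of the tree that violate $H$. The product of $\chi$ with a light function has the form required of $Q$. In \ref{Rb} we have $g-f=\chi\cdot(g-f)$. In \ref{Rc}, let $\chi_j$ indicate that the tree finds no error and outputs $j$. Then
\[ \sum_jg_j-f=\sum_j(g_j-\chi_jf)-\chi f, \]
and each $g_j-\chi_jf$ is nonnegative and shallow.
\end{proof}

A \emph{matching} is a set of disjoint edges on $[N]$. Two matchings are \emph{compatible} if their union is a matching, and a vertex is \emph{free} in a matching that does not cover it. Fix a matching $\rho_0$ with $N_0$ free vertices. All further edges will join these vertices, so only $2^{k^{O(1)}}$ matchings occur below. Let $\mathcal R$ be the set of \emph{chains} $\rho=(\rho_1,\dots,\rho_d)$, where $\rho_0\subseteq\rho_1\subseteq\dots\subseteq\rho_d$ and $\rho_i$ is a matching with $N_i$ free vertices.

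For each described variable of level $i$ we define a procedure, depending on $\rho_1,\dots,\rho_i$, that gives it a value. The procedure queries $\beta$. It also asks fewer than $2K$ \emph{questions} of the form ``what is the partner of $u$?'', which are answered from a matching $\mu\supseteq\rho_i$. We say that $\mu$ \emph{forces} a literal if it covers every vertex asked about and the resulting value makes the literal true. It forces a term if it forces all its literals. For fixed $\beta$ and $\rho$, forcing is preserved when $\mu$ is extended, and no matching forces both a literal and its negation.

\begin{definition}\label{def:eval}
The procedures and the auxiliary gates are defined by induction on the level. To evaluate a bit of $z_u$, ask for the partner $v$ of $u$ and return that bit of the least string $a$ with $\eta_u(a)=v$.

Let $g$ be a described gate of level $i$, and fix $\rho_1,\dots,\rho_{i-1}$. A \emph{slot} is a pair $(j,\sigma)$, where $j\in[s]$ and $\sigma$ is a matching of at most $r$ edges on the free vertices of $\rho_{i-1}$. Order the slots by $j$, breaking ties in a fixed way. The slot is \emph{valid} if $\rho_{i-1}\cup\sigma$ forces $t_{g,j}$. Validity is decided by a tree that reads $t_{g,j}$ from $\beta$ and runs the procedures for its variables.

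For each matching $\mu\supseteq\rho_{i-1}$, introduce an auxiliary gate of level $i$. It lists, in the order of slots, the accepting paths of the validity trees of all slots $(j,\sigma)$ with $\sigma$ compatible with $\mu$. Search this gate by Lemma~\ref{lem:search}, and let $\first(g,\mu)$ be the slot to which the returned term belongs. If the search returns $\infty$, put $\first(g,\mu)=\infty$. If the list is empty, omit the gate and use the same value.

The \emph{procedure for} $g$ starts with $\mu_1=\rho_i$. In round $h=1,2,\dots$ it acts as follows.
\begin{enumerate}
\item If $\first(g,\mu_h)=\infty$, return $\infty$. Otherwise let $\first(g,\mu_h)=(j,\sigma)$ and $\sigma_h=\sigma\setminus\mu_h$.
\item If $\sigma_h=\emptyset$, return $j$.
\item If $|\sigma_1|+\dots+|\sigma_h|\ge K$, declare an \emph{overflow} and return $\infty$.
\item Ask for the partners of all vertices of $\sigma_h$. Let $\pi_h$ be the set of edges obtained, and put $\mu_{h+1}=\mu_h\cup\pi_h$.
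\end{enumerate}
The variable $y_{g,j}$ gets value $1$ exactly when the returned value is at most $j$.
\end{definition}

For every $\beta$, a slot returned as $\first(g,\mu_h)$ is compatible with $\mu_h$, although it need not be valid. So the vertices of $\sigma_h$ are free in $\mu_h$, and the procedure is always well defined. It has at most $K$ rounds and asks fewer than $2K$ questions.

The validity trees for a gate of level $i$ query only variables of $\REF^{\PAR_N}_{d,k}$ and auxiliary variables of levels below $i$. Hence the auxiliary gates have the levels stated, and \emph{none has level above $d$}. If the procedures below level $i$ make $k^{O(1)}$ queries to $\beta$, then the auxiliary gates of level $i$ have $2^{k^{O(1)}}$ terms of width $k^{O(1)}$, and searching them takes $k^{O(1)}$ queries. By induction these bounds hold on all $d$ levels. There are $2^{k^{O(1)}}$ auxiliary gates. By Lemma~\ref{lem:rules}\ref{Ra}, it remains to prove $1\lesssim0$.

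We first bound the number of overflows. Let $g$ have level $i$, and let $\pi$ be a matching on the free vertices of $\rho_i$. Let $O_g(\rho,\pi)$ be $1$ if $\pi$ answers all questions of the procedure for $g$, the procedure overflows, and $\pi$ is exactly the set of edges obtained. Otherwise let it be $0$. This is a shallow function of $\beta$.

\begin{lemma}\label{lem:switch}
For every described gate $g$,
\[ 2^K\sum_{\rho\in\mathcal R}\sum_\pi O_g(\rho,\pi)\lesssim|\mathcal R|. \]
\end{lemma}
\begin{proof}
Let $g$ have level $i$. Then $O_g$ depends only on $\rho_1,\dots,\rho_i$, and all such initial segments have equally many extensions to a chain. So we may fix $\rho_1,\dots,\rho_{i-1}$, and prove the inequality with $\mathcal R$ replaced by the set $X$ of choices for $\rho_i$. Write $m=N_i$.

\emph{Encoding.} Suppose that $O_g(\rho,\pi)=1$ and that the overflow occurs in round $e$. Shrink $\sigma_e$ so that $|\sigma_1|+\dots+|\sigma_e|=K$. For $h<e$, the matching $\pi_h$ covers the vertices of $\sigma_h$ and avoids those of all later $\sigma_{h'}$. It follows that
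\[ \mu_h^*=\mu_h\cup\sigma_h\cup\dots\cup\sigma_e \]
is a matching for every $h\le e$. The matching $\mu_1^*$ extends $\rho_{i-1}$ and has $m-2K$ free vertices. Let $U_h$ consist of these free vertices and the vertices of $\sigma_h$. Then $|U_h|\le m$. For $h<e$, all vertices of $\pi_h$ lie in $U_h$, since $\pi_h$ avoids $\rho_i$ and every $\sigma_{h'}$ with $h'\ne h$.

The \emph{code} of $(\rho_i,\pi)$ consists of $\mu_1^*$ and $K$ entries, one for each edge of $\sigma_1,\dots,\sigma_e$ in order. The entry for an edge of $\sigma_h$ gives its position in the slot $\first(g,\mu_h)$ and a bit telling whether it is the last edge of $\sigma_h$. It also gives two numbers in $[m]$. For $h<e$ these locate in $U_h$ the partners of its endpoints under $\pi_h$, and for $h=e$ they are $1$.

Let $Z$ be the set of all objects of this format. It does not depend on $\beta$. Let $a_l$ be the number of matchings on $N_{i-1}=m^6$ vertices with $l$ free vertices. Counting the ways to add or remove an edge gives $a_{l-2}/a_l=l(l-1)/(m^6-l+2)$. Since $|X|=a_m$ and $2r<m$,
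\begin{equation}\label{e:codes}
|Z|=a_{m-2K}\,(2rm^2)^K\le|X|\left(\frac{2rm^4}{m^6-m}\right)^K\le2^{-K}|X|.
\end{equation}

\emph{Decoding.} Given $z\in Z$, the decoder starts from $\mu_1^*$. In round $h$ it computes $\first(g,\mu_h^*)$ and uses the entries to read off $\sigma_h$ from this slot. Unless all entries are used up, it also reads off $\pi_h$ and puts $\mu_{h+1}^*=(\mu_h^*\setminus\sigma_h)\cup\pi_h$. At the end it outputs $\mu_1^*\setminus\bigcup_h\sigma_h$ and $\bigcup_h\pi_h$. If some step cannot be carried out, it outputs nothing. For fixed $z$, the output $\mathrm{Dec}(z)$ is a shallow function of $\beta$.

On the code of $(\rho_i,\pi)$, the decoder is correct provided that
\begin{equation}\label{e:first}
\first(g,\mu_h^*)=\first(g,\mu_h)\qquad\text{for all }h\le e.
\end{equation}
A tree of depth $k^{O(1)}$ either confirms \eqref{e:first} or finds an error. To see this, put $A=\first(g,\mu_h)$ and $A^*=\first(g,\mu_h^*)$. The slot $A$ is compatible with $\mu_h^*$. For $h<e$ its matching is contained in $\mu_h^*$, and for $h=e$ its union with $\mu_e$ contains $\mu_e^*$. Also $A^*$, if it is a slot, is compatible with $\mu_h\subseteq\mu_h^*$. If $A\ne A^*$, consider the earlier of the two. If it is not valid, \ref{S1} finds an error in the gate that returned it. If it is valid, \ref{S2} finds an error in the other gate.

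Writing $[\cdot]$ for an indicator, Lemma~\ref{lem:rules}\ref{Rc} now gives
\[ O_g(\rho,\pi)\lesssim\sum_{z\in Z}[\mathrm{Dec}(z)=(\rho_i,\pi)]. \]
Sum this over $\rho_i$ and $\pi$. For each $z$ the indicators add up to a shallow function with values in $\{0,1\}$, which is $\lesssim1$. So the total is $\lesssim|Z|$, and \eqref{e:codes} completes the proof.
\end{proof}

Next we assign weights to clauses. Fix $\beta$, a chain $\rho$, and a set $Y$ of at most $k$ described variables. A \emph{branch} for $Y$ is a matching $\pi$ on the free vertices of $\rho_d$ such that $\rho_d\cup\pi$ answers all questions of the procedures for $Y$, and every edge of $\pi$ contains a vertex that is asked about.

Run these procedures one after another, starting from $\rho_d$. Whenever a question concerns a free vertex, match it with a uniformly random other free vertex. This is always possible, as there are at most $r$ questions and $N_d=2r+1$. The added edges form a branch, and a given branch $\pi$ arises with probability
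\[ \omega(\pi)=\prod_{j=0}^{|\pi|-1}\frac1{N_d-2j-1}, \]
whatever the order of the procedures. With $M=N_d!$, all numbers $M\omega(\pi)$ are integers.

Let $C$ be a clause of width at most $k$ in the described variables. Let $b(C,\rho,\pi)$ indicate that $\pi$ is a branch for the variables of $C$. Let $f(C,\rho,\pi)$ indicate that, in addition, $\rho_d\cup\pi$ forces $\overline C$. Put
\[ W(C)=\sum_{\rho\in\mathcal R}\sum_\pi M\omega(\pi)f(C,\rho,\pi),\qquad \Lambda=M|\mathcal R|. \]
Then $W(C)/\Lambda$ is the probability that $C$ is evaluated as false, for a random chain and random answers. Consequently the following hold for \emph{every} $\beta$:
\begin{equation}\label{e:exact}
\sum_\pi\omega(\pi)b(C,\rho,\pi)=1,\qquad W(\emptyset)=\Lambda,\qquad W(C)=W(C\lor y)+W(C\lor\neg y).
\end{equation}
In the last equation $|C|<k$ and $y$ does not occur in $C$; it follows by running the procedure for $y$ last. For a port $p$, put $w_p=W(C_p)$, where $C_p$ is read from $\beta$. This is a sum of $2^{k^{O(1)}}$ nonnegative shallow functions.

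\begin{lemma}\label{lem:flow}
We have $\Lambda\lesssim\sum_a w_a$, where $a$ ranges over the axioms.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:rules}\ref{Rb} with the trees that check the conditions of $\REF^{\PAR_N}_{d,k}$. By \eqref{e:exact} we obtain $\Lambda\lesssim w_\bot$, then $w_u\lesssim w_{u^0}+w_{u^1}$ for each cut, and $w_{u^0}+w_{u^1}\lesssim w_u$ for each split. In the same way, for $p\in\In$,
\[ w_p\lesssim\sum_{q\in\Out}[\link(p)=q\text{ and }\back(q)=p]\,w_q. \]
The right-hand sides add up to $\sum_q\chi_qw_q$, where $\chi_q=[\link(\back(q))=q]$. Since $(1-\chi_q)w_q$ is a sum of nonnegative shallow functions, $\sum_{p\in\In}w_p\lesssim\sum_{q\in\Out}w_q$. Add this to the inequalities for $\bot$, the cuts and the splits. All ports other than the axioms cancel.
\end{proof}

\begin{lemma}\label{lem:axioms}
For every axiom $a$,
\[ w_a\lesssim M\sum_g\sum_{\rho\in\mathcal R}\sum_{\pi'}O_g(\rho,\pi'), \]
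where $g$ ranges over the described gates.
\end{lemma}
\begin{proof}
It suffices to show, for fixed $\rho$ and $\pi$, that
\begin{equation}\label{e:local}
f(C_a,\rho,\pi)\lesssim\sum_{g,\pi'}b(C_a,\rho,\pi)\,O_g(\rho,\pi').
\end{equation}
The lemma then follows by multiplying by $M\omega(\pi)$, summing, and using the first equation of \eqref{e:exact}.

We prove \eqref{e:local} by Lemma~\ref{lem:rules}\ref{Rc}. Suppose that $f(C_a,\rho,\pi)=1$, so that also $b(C_a,\rho,\pi)=1$, and put $\mu=\rho_d\cup\pi$. The tree first checks the condition on $a$. Unless it finds an error, $C_a$ contains the named clause $E$, and so $\mu$ forces $\overline E$.

The clause $E$ cannot belong to $\PAR_N$. For if the forced value of $z_u$ names $v$, then $\mu$ matches $u$ with $v$, and the forced value of $z_v$ names $u$.

So $E$ belongs to a described gate $g$, say of level $i$. It mentions a variable of $g$, and hence $\mu$ answers all questions of the procedure for $g$. The tree runs this procedure. If it overflows, the tree outputs $g$ and the set $\pi'$ of edges obtained, for which $O_g(\rho,\pi')=1$. Otherwise the procedure returns some $j^*\in[s]\cup\{\infty\}$ in a round $h$, with $\mu_h\subseteq\mu$. We go through the three kinds of clause in \eqref{c:gate}.

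Case 1: $E$ is $\neg y_{g,j-1}\lor y_{g,j}$. Then $j^*\le j-1$ and $j^*>j$, which is impossible.

Case 2: $E$ is $\neg t_{g,j}\lor y_{g,j}$. Then $j^*>j$ and $\mu$ forces $t_{g,j}$. Let $\sigma$ consist of the edges of $\mu\setminus\rho_{i-1}$ that answer questions of the procedures for the variables of $t_{g,j}$. There are at most $r$ of them. So $(j,\sigma)$ is a valid slot, it is compatible with $\mu_h$, and it precedes $\first(g,\mu_h)$. The tree finds an error by \ref{S2}.

Case 3: $E$ is $\neg y_{g,j}\lor y_{g,j-1}\lor\ell$ with $\ell\in t_{g,j}$. Then $j^*=j$, so $\first(g,\mu_h)=(j,\sigma)$ with $\sigma\subseteq\mu$. This slot is not valid, because $\mu$ forces $\neg\ell$. The tree finds an error by \ref{S1}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
There are $4s$ axioms and $ds$ described gates. Lemmas \ref{lem:flow}, \ref{lem:axioms} and \ref{lem:switch} give
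\[ 2^K\Lambda\lesssim4s\cdot M\cdot ds\cdot|\mathcal R|=4ds^2\Lambda. \]
For large $N$ we have $2^K=s^3>4ds^2$, and therefore $1\lesssim0$. Lemma~\ref{lem:rules}\ref{Ra} yields a $\uSA$ refutation of $H$. Together with the auxiliary gates, it is a $\uSA_d$ refutation of $\REF^{\PAR_N}_{d,k}$ of complexity $k^{O(1)}$.
\end{proof}

\begin{remark}
The proof uses two properties of the encoding. Each item of the description is computed from the variables of the statement by a tree of depth $k^{O(1)}$. And when one of the listed conditions fails, a tree of depth $k^{O(1)}$ finds a false clause. Theorem~\ref{thm:two} holds for every encoding with these properties.
\end{remark}

\begin{remark}
The usual form of a restriction argument first chooses a restriction that is good for all gates, and then proceeds by induction along the proof. Saying that some gate is bad takes a disjunction over all gates, which costs an extra level. Our refutation never says this. It evaluates each described gate with auxiliary gates of the same level, and it takes the union bound by adding inequalities. Addition also replaces the induction, because each conclusion of the described proof is used at most once. The last point fails for Resolution, where a clause may be reused and its weight would be counted many times.
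\end{remark}

\begin{thebibliography}{99}

\bibitem{PAP} N.~Arteche, A.~Atserias, S.~F. de Rezende, and E.~Khaniki. The proof analysis problem. arXiv:2506.16956, 2025.

\bibitem{PAP2} N.~Arteche, S.~F. de Rezende, E.~Khaniki, and K.~Risse. The proof analysis problem for constant-depth Frege. arXiv:2611.08305, 2026.

\bibitem{AL} A.~Atserias and M.~Lauria. Circular (yet sound) proofs in propositional logic. \emph{ACM Transactions on Computational Logic}, 24(3), 2023.

\bibitem{AM} A.~Atserias and M.~M\"uller. Automating resolution is NP-hard. \emph{Journal of the ACM}, 67(5), 2020.

\bibitem{Beame} P.~Beame. A switching lemma primer. Technical report, University of Washington, 1994.

\bibitem{BP} P.~Beame and T.~Pitassi. An exponential separation between the parity principle and the pigeonhole principle. \emph{Annals of Pure and Applied Logic}, 80(3), 1996.

\bibitem{BPU} S.~Bellantoni, T.~Pitassi, and A.~Urquhart. Approximation and small-depth Frege proofs. \emph{SIAM Journal on Computing}, 21(6), 1992.

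\bibitem{BB} I.~Bonacina and M.~L. Bonet. On the strength of Sherali-Adams and Nullstellensatz as propositional proof systems. In \emph{Proc. LICS}, 2022.

\bibitem{CP} S.~Cook and T.~Pitassi. A feasibly constructive lower bound for resolution proofs. \emph{Information Processing Letters}, 34(2), 1990.

\bibitem{dRPR} S.~F. de Rezende, A.~Potechin, and K.~Risse. Clique is hard on average for unary Sherali-Adams. In \emph{Proc. FOCS}, 2023.

\bibitem{GG} O.~Gabber and Z.~Galil. Explicit constructions of linear-sized superconcentrators. \emph{Journal of Computer and System Sciences}, 22(3), 1981.

\bibitem{Garlik} M.~Garl\'{\i}k. Resolution lower bounds for refutation statements. In \emph{Proc. MFCS}, 2019.

\bibitem{GHJ} M.~G\"o\"os, A.~Hollender, S.~Jain, G.~Maystre, W.~Pires, R.~Robere, and R.~Tao. Separations in proof complexity and TFNP. In \emph{Proc. FOCS}, 2022.

\bibitem{Grigoriev} D.~Grigoriev. Linear lower bound on degrees of Positivstellensatz calculus proofs for the parity. \emph{Theoretical Computer Science}, 259, 2001.

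\bibitem{KPS} E.~Khaniki, J.~Pich, and D.~Sokolov. Efficient adversaries. arXiv:2611.37552, 2026.

\bibitem{Krajicek} J.~Kraj\'{\i}\v{c}ek. Lower bounds to the size of constant-depth propositional proofs. \emph{Journal of Symbolic Logic}, 59(1), 1994.

\bibitem{KPW} J.~Kraj\'{\i}\v{c}ek, P.~Pudl\'ak, and A.~Woods. An exponential lower bound to the size of bounded depth Frege proofs of the pigeonhole principle. \emph{Random Structures and Algorithms}, 7(1), 1995.

\bibitem{LLR} J.~Li, Y.~Li, and H.~Ren. Metamathematics of resolution lower bounds: a TFNP perspective. Preprint, 2024.

\bibitem{PS} J.~Pich and R.~Santhanam. Why are proof complexity lower bounds hard? In \emph{Proc. FOCS}, 2019.

\bibitem{PBI} T.~Pitassi, P.~Beame, and R.~Impagliazzo. Exponential lower bounds for the pigeonhole principle. \emph{Computational Complexity}, 3, 1993.

\bibitem{Pudlak03} P.~Pudl\'ak. On reducibility and symmetry of disjoint NP pairs. \emph{Theoretical Computer Science}, 295, 2003.

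\bibitem{Pudlak20} P.~Pudl\'ak. Reflection principles, propositional proof systems, and theories. arXiv:2007.14835, 2020.

\bibitem{Razborov} A.~A. Razborov. Bounded arithmetic and lower bounds in Boolean complexity. In \emph{Feasible Mathematics II}. Birkh\"auser, 1995.

\bibitem{ST} R.~Santhanam and I.~Tzameret. Iterated lower bound formulas: a diagonalization-based approach to proof complexity. In \emph{Proc. STOC}, 2021.

\bibitem{WPHP} Resolution lower bounds versus the weak pigeonhole principle. arXiv:2612.22676, 2026.

\end{thebibliography}

\end{document}
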